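\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bV}{\mathbf V}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\Qb}{\overline{\mathbf Q}_p}
\newcommand{\Zb}{\overline{\mathbf Z}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
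\newcommand{\LG}{{}^LG}
\newcommand{\LB}{{}^LB}
\newcommand{\LT}{{}^LT}
\newcommand{\vp}{\varphi}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\val}{val}

\title{The Bernstein center and the moduli space of $p$-adic L-parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

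\begin{document}

\begin{abstract}
With coefficients in which $p$ is invertible, the connected components of the moduli space of L-parameters of a $p$-adic group are known, and they are expected to reflect the blocks of its smooth representations. We study coefficients at $p$, where the moduli space is the Emerton--Gee stack. For every connected reductive group $G$ over a finite extension $F$ of $\bQ_p$, we prove that the ring of functions on this stack is isomorphic to the Bernstein center of the category of smooth $p$-power torsion representations of $G(F)$. In particular, its connected components are in bijection with the blocks. There is no hypothesis on $p$, on the ramification of $G$, or on the center of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, a finite extension $F$ of $\bQ_p$, and a connected reductive $F$-group $G$ with center $Z$. The categorical local Langlands program predicts that smooth representations of $G(F)$ can be realized as sheaves on a moduli stack of L-parameters. Any such realization gives a homomorphism from the ring of functions on the stack to the Bernstein center, i.e., the endomorphism ring of the identity functor. On idempotents, this relates connected components to blocks.\smallskip

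When $p$ is invertible in the coefficients, the stack was constructed in \cite{DHKM}, \cite{Zhu}, and \cite{FS}. Its components were determined by Dat--Helm--Kurinczuk--Moss \cite{DHKM} in many cases and by Cotner \cite{Cotner} over every integral domain over $\ov{\bZ}[1/p]$. The comparison with representation theory is harder. For example, the two rings were identified for $\GL_n$ in \cite{HM}, and the $\ov{\bZ}[1/p]$-blocks were described in \cite{DF} when $G$ is tame and $p$ does not divide the order of its Weyl group.\smallskip

Our subject is the prime which these works exclude, and there we carry out the comparison for all $G$. Let $\Lambda$ be the ring of integers of a sufficiently large finite extension of $\bQ_p$, and let $\Rep_\Lambda(G(F))$ be the category of smooth representations on $\Lambda$-modules in which every vector is killed by a power of $p$. The appropriate moduli space is now the formal stack $\cX_G$ over $\Lambda$ of \'etale $(\vp,\Gamma)$-modules with $\LG$-structure. It was introduced for $\GL_n$ by Emerton and Gee \cite{EG}, and for other groups in \cite{Lin} and \cite{Min}. For $\GL_n$, Emerton--Gee--Hellmann \cite[\S 6.1]{EGH} conjecture a fully faithful functor from smooth representations to coherent sheaves on $\cX_G$, at the level of derived categories; see \cite{DEG} for $\GL_2(\bQ_p)$.\smallskip

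For an abelian locally profinite group $H$, put $\Lambda[[H]]=\varprojlim(\Lambda/p^a)[H/U]$, the limit being over $a\geq 1$ and compact open subgroups $U$. Let $T$ be a maximal torus of a Borel subgroup of the quasi-split inner form of $G$. A continuous character $\delta\colon T(F)\to\Zb^\times$ has an L-parameter $\rho_\delta$, which is a $\Zb$-point of $\cX_G$.

\begin{theorem}\label{theorem:main}
There is a unique isomorphism of topological $\Lambda$-algebras
\[
\Lambda[[Z(F)]]\xrightarrow{\ \sim\ }\cO(\cX_G)
\]
under which $z\in Z(F)$ goes to a function with value $\delta(z)$ at each $\rho_\delta$. Consequently $\cO(\cX_G)$ is isomorphic to the Bernstein center of $\Rep_\Lambda(G(F))$.
\end{theorem}

\begin{theorem}\label{theorem:components}
Let $Z'$ be the finite group of elements of $Z(F)$ of order prime to $p$, and suppose that $\Lambda$ contains the $|Z'|$th roots of unity. The connected components of $\cX_G$ and the blocks of $\Rep_\Lambda(G(F))$ are in bijection, both being indexed by $\Hom(Z',\Lambda^\times)$.
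\end{theorem}

The representation-theoretic half of these statements is essentially due to Ardakov--Schneider \cite{AS} (see also \cite{Dotto}), so our work is on the Galois side. The closest earlier results there are those of Le--Strauch--Wang \cite{LSW}. For $G=\GL_n$ and $p$ odd, they determine the components of $\cX_G$ and of its generic fiber. They also compute, up to locally nilpotent functions, the functions on a different stack, that of all rank $n$ $(\vp,\Gamma)$-modules over the Robba ring. As in their computation, we restrict to $T$ and look for symmetries among Laurent coefficients. The symmetries are harder to find for $\cX_G$, since a function on it can be evaluated only at \'etale modules.\smallskip

Theorem~\ref{theorem:main} is global in nature, for the deformation ring of a single residual parameter carries many invariant functions, such as traces. One would like to show that a function is determined by its values at $\LT$-valued parameters by means of the infinite fern \cite{GM}, \cite{Chenevier}, \cite{Nakamura}, \cite{BIP}. The fern argument needs the trianguline deformations of a crystalline point to span its tangent space, and this fails for non-split groups. For the unramified $\mathrm{SU}_3$ over $\bQ_p$, a general crystalline point has two refinements, which account for at most $7$ of the $8$ dimensions. We replace the spanning statement by a norm argument on the Grothendieck--Springer resolution. That this variety models deformations of crystalline points is an idea from \cite{BHS}.\smallskip

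The proof has the following steps.
\begin{enumerate}
\item (Section~\ref{ss:analytic}) A function $f$ on $\cX_G$ is analytic on the admissible locus in a variety of filtered parameters, and so is its leading term in the normal directions.
\item (Section~\ref{ss:laurent}) For principal series types, the Laurent coefficients in the Frobenius variable extend over a whole flag variety, so they are algebraic.
\item (Section~\ref{ss:meet}) Every component of $\cX_G$ contains an $\LT$-valued parameter. As in \cite{Cotner}, this starts from complete reducibility and Steinberg's theorems.
\item (Section~\ref{ss:inj}) If $f$ vanishes at every $\rho_\delta$, then it vanishes to infinite order at many of them, and $f=0$ by the results of Pa\v{s}k\=unas--Quast \cite{PQ} on deformation rings.
\item (Section~\ref{ss:support}, Appendix~\ref{appendix}) The function $\delta\mapsto f(\rho_\delta)$ is given by a measure on $Z(F)$.
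\item (Section~\ref{ss:central}) Every such measure occurs. The issue here is a disconnected center.
\end{enumerate}
We do not construct the conjectural functor. Also, since the method uses $p$-adic Hodge theory, it does not compute the functions on the special fiber of $\cX_G$, apart from the idempotents.

\subsection{Notation}

Let $\Gal_F\supset W_F\supset I_F\supset P_F$ be the absolute Galois, Weil, inertia, and wild inertia groups. Let $\Fr$ be a geometric Frobenius element; class field theory sends these to uniformizers. Let $v$ be the valuation on $\Qb$ with $v(p)=e(F/\bQ_p)$, and put $k=\ov{\bF}_p$. Let $\Sigma$ be the set of embeddings $F\to\Qb$, each extended once and for all to $\ov F$. Let $E/F$ be a finite Galois extension splitting $G$, put $Q=\Gal(E/F)$, and let $\LG=\hat G\rtimes Q$, where $Q$ preserves a pinning with Borel pair $(\hat B,\hat T)$. Write $\LB=\hat B\rtimes Q$ and $\LT=\hat T\rtimes Q$. Let $W$ be the Weyl group of $\hat T$ and $\hat A=(\hat T^Q)^\circ$. Fix a closed embedding $\LG\subset\GL_n$.

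A \emph{parameter} over a topological ring $A$ is a continuous homomorphism $\Gal_F\to\LG(A)$ lifting the projection to $Q$. A \emph{Weil parameter} is such a homomorphism $W_F\to\LG(\Qb)$ with open kernel. Conjugation is always by $\hat G$. We assume that $L=\Lambda[1/p]$ contains all conjugates of $E$. Both rings in Theorem~\ref{theorem:main} commute with finite extension of $L$, so we enlarge $L$ freely. Since $\cX_G$ and $Z$ are unchanged by inner twisting, we take $G$ to be quasi-split except in Lemma~\ref{lemma:center}.

\section{An example}

We outline steps (2), (4), and (5) for $F=\bQ_p$ and $G=\PGL_2$, where parameters are two-dimensional representations of determinant $1$. Nothing later depends on this section.\smallskip

Let $f\in\cO(\cX_G)$. There is a measure $\mu$ on $\bQ_p^\times$ with $f(\delta\oplus\delta^{-1})=\int\delta\,d\mu$. Fix $j\geq1$ and a smooth character $\chi$ with $\chi(p)=1$ and $\chi^2$ ramified, and let $\chi_z$ be its unramified twist with $\chi_z(p)=z$. Consider filtered modules with Weil representation $\chi_z\oplus\chi_z^{-1}$, filtration jumps $\pm j$, and Hodge line $x\in\bP^1$. For $x\neq0,\infty$ these are admissible on the annulus $|v(z)|\leq j$. On one boundary circle $x=0$ is also allowed, and on the other $x=\infty$ is. Write the value of $f$ as $\sum_i c_i(x)z^i$. One circle shows that $c_i$ is regular at $0$ and the other that it is regular at $\infty$, so $c_i$ is constant. The representations at $0$ and $\infty$ are split, and we obtain
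\[
\int_{p^i\bZ_p^\times}\chi(t)t^{j}\,d\mu=\int_{p^i\bZ_p^\times}\chi(t)t^{-j}\,d\mu .
\]
Varying $\chi$ and $j$ shows that $\mu$ is supported on $\{\pm1\}$. The point $-1$ is removed by a congruence between induced representations.\smallskip

Now suppose that $\mu=0$. Then $f$ vanishes on all of the above families; let $m\geq1$ be the least order to which it does so. The normal space to a family is the Borel subalgebra $\fb_x\subset\mathfrak{sl}_2$. Thus a Laurent coefficient $P$ of the leading term of $f$ is a function on the variety of pairs $(x,u)$ with $u\in\fb_x$. Writing $u=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$, it is a form of degree $m$ in $a,b,c$ and $h=\sqrt{a^2+bc}$. Our families accumulate at their reducible members within the space of reducible representations, so $f$ vanishes to order $m$ along that space too. It follows that the norm $P(h)P(-h)$, a form of degree $2m$, is divisible by both $b^{2m}$ and $c^{2m}$. Hence $P=0$, and $m$ cannot be finite.

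\section{Preliminaries}

\subsection{The moduli stack}

For a finite extension $K/\bQ_p$ and a $\Lambda$-algebra $A$ in which $p$ is nilpotent, let $\bA_{K,A}$ be the Laurent series ring over which $(\vp,\Gamma)$-modules for $K(\mu_{p^\infty})/K$ are defined \cite[Ch.\ 2]{EG}. Put $\Gamma_{E/F}=\Gal(E(\mu_{p^\infty})/F)$, which acts on $\hat G$ through $Q$. Let $\cX_G(A)$ be the groupoid of $\hat G$-torsors on $\Spec\bA_{E,A}$ with commuting semilinear actions of $\vp$ and $\Gamma_{E/F}$, subject to the following condition. By Galois descent, each representation of $\LG$ gives an \'etale $\vp$-module over $\bA_{F,A}$ with an action of $\Gamma$, and this action must be continuous. It is enough to check this for $\LG\subset\GL_n$.

Equivalently, a point is an \'etale $(\vp,\Gamma)$-module for $F$ with $\LG$-structure, together with an identification of its $Q$-torsor with the one attached to $\Gal_F\to Q$. The stack $\cX_G$ is functorial in $\LG$ and compatible with products. Shapiro's lemma gives $\cX_{\Res_{F'/F}H}=\cX_H$ for a reductive group $H$ over an intermediate field $F'$.

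\begin{lemma}\label{lemma:affine}
The morphism $\cX_G\to\cX_{\GL_n}$ is affine and of finite presentation.
\end{lemma}

\begin{proof}
The flat $\Lambda$-scheme $Y=(\GL_n\times Q)/\LG\cong\GL_n/\hat G$ is affine \cite[\S 9]{Alper}, so it has an equivariant closed embedding in a representation $V$ of $\GL_n\times Q$. Let $D\in\cX_{\GL_n}(A)$. As $\cX_{\GL_n}$ is limit preserving, we may take $A$ of finite type. Twisting by $D$ and the fixed $Q$-torsor gives a closed subscheme $Y_D$ of the total space of an \'etale $(\vp,\Gamma)$-module $V_D$. A lift of $D$ over an $A$-algebra $A'$ is an invariant section of $Y_D$ over $\bA_{F,A'}$. The $\vp$-invariant sections of $V_D$, regarded as a module over $\bA_{\bQ_p,A}$, form an affine $A$-scheme of finite type \cite[5.4.8]{EGimages}. Invariance under $\Gamma$ and membership in $Y_D$ are the vanishing of coefficients of Laurent series, so they are closed conditions.
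\end{proof}

Thus $\cX_G$ inherits the following properties from \cite{EG}. It is a limit preserving noetherian formal algebraic stack, its diagonal is affine of finite type, and its reduced substack is of finite type. A \emph{chart} is a smooth morphism $\Spf\cA\to\cX_G$ with $\cA$ noetherian; such an $\cA$ is formally of finite type over $\Lambda$, hence excellent. Any parameter with finite image over any $A$ defines a point of $\cX_G(A)$ by descent. For finite local $A$, Fontaine's equivalence shows that $\cX_G(A)$ is the groupoid of parameters. Hence the completion of a chart at a closed point $\bar\rho$ and the framed deformation ring $R^\square_{\bar\rho}$ are both versal, and they have a common formally smooth extension.

\begin{theorem}\cite[Theorems 1.1--1.3]{PQ}\label{theorem:PQ}
The ring $R^\square_{\bar\rho}$ is reduced and $\Lambda$-flat. If the derived group of $\hat G$ is simply connected and $\Lambda$ is large, then $R^\square_{\bar\rho}$ is flat over the framed deformation ring of the image of $\bar\rho$ in $\LG/\hat G_{\mathrm{der}}$, and this map induces a bijection on irreducible components.
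\end{theorem}

\subsection{Values of functions}

An element $f\in\cO(\cX_G)$ is a functorial choice of $f(x)\in A$ for $x\in\cX_G(A)$. It is determined by its values over finite local rings. We give $\cO(\cX_G)$ the topology in which the kernels of the evaluation maps $f\mapsto f(x)$ are a basis of neighborhoods of $0$.

Let $\rho$ be a parameter over a finite local $\Qb$-algebra $B$. By the Bruhat--Tits fixed point theorem, some conjugate of $\rho$ is defined over a finite $\Lambda$-subalgebra $B^\circ\subset B$. Evaluating $f$ on this model gives an element $f(\rho)\in B$.

\begin{lemma}\label{lemma:values}
The element $f(\rho)$ depends only on the $\hat G(B)$-conjugacy class of $\rho$.
\end{lemma}

\begin{proof}
Suppose that $\rho$ and $g\rho g^{-1}$ are both defined over $B^\circ$. Any element of $\hat G(B)$ congruent to $1$ lies in $\hat G(B^\circ)$ once $B^\circ$ is large enough. By the Cartan decomposition we may therefore assume that $g=\eta(\pi)$, with $\eta\in X_*(\hat T)$ and $\pi$ a uniformizer of $\Lambda$. In a basis of weight vectors, each matrix entry of $\rho_t=\eta(t)\rho\eta(t)^{-1}$ is $t^ia$ with $a,\pi^ia\in B^\circ$. So $\rho_t$ is defined over $C=B^\circ[t,t']/(tt'-\pi)$. The $p$-adic completion of $C$ embeds in that of $C[1/t]$, where $\rho_t$ is conjugate to $\rho$. Hence $f(\rho_t)$ is constant, and we put $t=1$ and $t=\pi$.
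\end{proof}

For a parameter $\rho$ over $\Qb$, we obtain an element $f_\rho$ of its characteristic $0$ framed deformation ring $R_\rho^\square$. Let $\ord_\rho f$ be the order of vanishing of $f_\rho$. If $u$ is a classical point of the generic fiber $\cU$ of a chart, with parameter $\rho$, then the completion of $\cU$ at $u$ is versal for deformations of $\rho$. Indeed, every such deformation is defined over some $B^\circ$, as in \cite[\S 2.3]{KisinFF}. In particular, $\ord_\rho f$ is the order of $f$ at $u$, and $\cU$ is smooth at $u$ if $H^2(F,\ad\rho)=0$.

\subsection{Tori and centers}\label{ss:tori}

The next lemma is a form of Tate's lifting theorem.

\begin{lemma}\label{lemma:lift}
Let $\hat G'\to\hat G$ be a $Q$-equivariant surjection of reductive groups whose kernel is a torus $\hat C$. Every parameter in $\LG$ over a finite local ring $A$ lifts to $\hat G'\rtimes Q$ over a finite faithfully flat $A$-algebra.
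\end{lemma}

\begin{proof}
The obstruction lies in $H^2(F,\hat C(A))$, which by local duality is $(X_*(\hat C)\otimes\hat{\bZ}(-1))_{\Gal_F}\otimes A^\times$. The first factor is finite, say of order $N$. Adjoin an $N$th root of each unit of $A$.
\end{proof}

Let $S$ be an $F$-torus split by a finite Galois extension $K$. A homomorphism $c\colon\Gal_K\to\hat S(A)$ defines a cocycle for the dual of $\Res_{K/F}S$ by Shapiro's lemma, and its image in $\hat S$ is the corestriction $\cores(c)$. Langlands \cite{Langlands} identifies smooth characters of $S(F)$ with classes of Weil parameters, functorially in $S$. Corestriction corresponds to restriction of characters, and restriction to composition with the norm.

Given a continuous $\delta\colon T(F)\to\Zb^\times$, extend it to $T(E)$, let $c\colon\Gal_E\to\hat T(\Zb)$ correspond to the extension, and let $\rho_\delta$ be the parameter with cocycle $\cores(c)$. The choice of extension will not matter. We regard elements of $\Lambda[[T(F)]]$ as measures. They are determined by their integrals against characters of finite order.

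\begin{lemma}\label{lemma:measure}
There is a continuous ring homomorphism $\cO(\cX_G)\to\Lambda[[T(F)]]$, $f\mapsto\mu_f$, such that $f(\rho_\delta)=\int\delta\,d\mu_f$ for all $\delta$ and all choices of extension.
\end{lemma}

\begin{proof}
The stack of rank one modules for $E$ is $[\Spf\Lambda[[E^\times]]/\Gm]$ by \cite[7.2.17]{EG}, \cite{Pham}. So $\cores$ defines a morphism $\Spf\Lambda[[T(E)]]\to\cX_G$, and we let $\mu_f$ be the pullback of $f$. If $\psi$ is a character of $T(E)/T(F)$ of finite order, then its corestriction is a coboundary over $\Qb$. Lemma~\ref{lemma:values} gives $\psi\mu_f=\mu_f$. These $\psi$ cut out $T(F)$, so $\mu_f$ is supported there.
\end{proof}

\begin{lemma}\label{lemma:center}
The Bernstein center of $\Rep_\Lambda(G(F))$ is $\Lambda[[Z(F)]]$.
\end{lemma}

\begin{proof}
The endomorphism ring of the forgetful functor is $M=\varprojlim(\Lambda/p^a)[G(F)/U]$, and the center $\mathfrak Z$ is the centralizer of $G(F)$ in $M$. The module $M$ is torsion-free and complete, and its reduction is the analogous ring over the residue field $\bF$ of $\Lambda$. So $\mathfrak Z\otimes\bF$ embeds in the center over $\bF$, which is $\bF[[Z(F)]]$ by the main theorem of \cite{AS}. By completeness, the inclusion $\Lambda[[Z(F)]]\subset\mathfrak Z$ is an equality.
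\end{proof}

\subsection{Crystalline periods in families}

The following is a special case of the theory in \cite[\S 5.2]{EGH}. We include a short proof. Here $t$ is the usual period of $\bZ_p(1)$.

\begin{lemma}\label{lemma:Dcris}
Let $A$ be a reduced affinoid algebra, and let $D$ be a $(\vp,\Gamma_K)$-module over the Robba ring of $K$ with coefficients in $A$. Suppose that its classical fibers come from crystalline representations with fixed Hodge--Tate weights, lying in $(-h,h)$. Then $M=(t^{-h}D)^{\Gamma_K}$ is finite projective over $A$, it specializes to $D_{\cris}$ over every finite $L$-algebra, and the Hodge filtrations form subbundles of $K\otimes_{K_0}M$.
\end{lemma}

\begin{proof}
Put $D'=t^{-h}D$. Let $y$ be the coordinate on $\Gm$, and twist $D'$ by the rank one module on which $\vp=y^{-1}$ and $\Gamma_K$ acts trivially. Let $\cH$ be $H^2$ of the Tate dual. By \cite[\S 4.4]{KPX}, $\cH$ is coherent on $\Sp A\times\Gm$, it commutes with base change, and
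\[
\Hom_C(\cH_C,C)=(D'_C)^{\Gamma_K,\,\vp=y}
\]
for each affinoid $\Sp C$ over $\Sp A\times\Gm$. Taking $C$ artinian, we see that the fiber of $\cH$ over a classical point of $\Sp A$ has the same dimension as $D_{\cris}$ and is supported at the eigenvalues of $\vp$. These have bounded valuation. So the support of $\cH$ is closed in $\Sp A\times\bP^1$, hence finite over $A$, and $\cH$ is a projective $A$-module because its rank is constant.

Let $g(y)$ be the characteristic polynomial of $y$ on $\cH$, and take $C=A[y]/(g)$. Since $C\cong\Hom_A(C,A)$, the display becomes $\Hom_A(\cH,A)=(D')^{\Gamma_K,\,g(\vp)=0}$, compatibly with base change. The right side is $M$, since $g(\vp)M$ vanishes at all classical points. Its base change to a finite $L$-algebra injects into $D_{\cris}$, and has the same length. Finally, $\Fil^i$ is the kernel of the localization map $K\otimes_{K_0}M\to t^{-h}D^+_{\mathrm{dif}}/t^iD^+_{\mathrm{dif}}$, taken at a large finite level of the cyclotomic tower. This is a map of vector bundles of constant rank.
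\end{proof}

\subsection{Complete reducibility}

We use \cite{BMR}, including its Section~6 on disconnected groups.

\begin{lemma}\label{lemma:steinberg}
Work over an algebraically closed field. Let $\Theta\subset\LT$ be a finite subgroup, let $H=Z_{\hat G}(\Theta)^\circ_{\mathrm{red}}$, and let $g\in\LG$ normalize $\Theta$. After conjugating by $H$ and passing to a limit under a cocharacter of $H$, the element $g$ normalizes $\hat T$. No limit is needed if $g$ is semisimple. If $\Theta\subset Q$, then we can arrange that $g\in\LT$.
\end{lemma}

\begin{proof}
Subgroups of $\LT$ are completely reducible, so $H$ is reductive \cite[3.12, 3.22]{BMR}. The sum of the positive coroots of $\hat G$ is a cocharacter of $H$. It follows that $(H\cap\hat B,H\cap\hat T)$ is a Borel pair of $H$ and that $\hat T$ is the centralizer of $H\cap\hat T$. By \cite[7.2, 7.5]{Steinberg}, an $H$-conjugate of $g$ normalizes $H\cap\hat B$, and also $H\cap\hat T$ if $g$ is semisimple. In general $g=ug_0$, with $u\in H\cap\hat B$ unipotent and $g_0$ normalizing the pair, and $g_0$ is the limit of $g$ under the sum of the positive coroots of $H$. If $\Theta\subset Q$, then each simple root of $\hat G$ has a positive multiple which restricts to a root of $H$; see \cite{ALRR}. So $g_0$ sends simple roots to positive roots, and $g_0\in\LT$.
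\end{proof}

\begin{lemma}\label{lemma:residual}
Every connected component of $\cX_G$ contains a parameter $\bar\rho$ over $k$ whose image normalizes $\hat T$ and which satisfies $\bar\rho(I_F)\subset\LT$.
\end{lemma}

\begin{proof}
Limits under cocharacters do not change the component, so we may take $\bar\rho$ completely reducible. Then $\bar\rho(P_F)$ is completely reducible \cite[3.10]{BMR}. By Sylow's theorem it is conjugate into $\LB$, and hence into $\LT$. By Sylow's theorem again, we may assume that $\bar\rho(P_F)\subset Q$. The group $\bar\rho(I_F)$ is generated over $\bar\rho(P_F)$ by one element of order prime to $p$, so Lemma~\ref{lemma:steinberg} conjugates it into $\LT$. Now apply the same lemma to $\Theta=\bar\rho(I_F)$ and $g=\bar\rho(\Fr)$.
\end{proof}

\section{Reduction to flag varieties}

\subsection{Filtered parameters}\label{ss:filtered}

Let $\lambda\in X_*(\hat T)^\Sigma$ be regular and dominant. Put $\cF=(\hat G/\hat B)^\Sigma$ and $\fg=(\Lie\hat G)^\Sigma$. A point $x=g\hat B^\Sigma$ gives each representation of $\LG$ a $\Sigma$-tuple of decreasing filtrations, split by $g\lambda g^{-1}$. For the adjoint representation, $\Fil^0$ is the Borel subalgebra $\fb_x\subset\fg$ fixing $x$.

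Let $\tau$ be the restriction to $I_F$ of a Weil parameter, and choose a finite Galois extension $K/F$ containing $E$ with $\tau(I_K)=1$. Let $\bV$ be the variety of pairs $(r,x)$, where $r$ is a Weil parameter extending $\tau$ and $x\in\cF$. It is the product of $\cF$ and a torsor under $\hat H=Z_{\hat G}(\tau)$, so it is smooth. The group $\hat H$ acts on it by conjugation.

The tensor category of $(\vp,\Gal(K/F))$-modules is equivalent to that of representations of $W_F/I_K$ \cite[\S 4]{BS}, and under this equivalence a Hodge filtration becomes a $\Sigma$-tuple of filtrations. Thus $(r,x)$ attaches a filtered module to each representation of $\LG$. Call $(r,x)$ \emph{admissible} if these are weakly admissible. It is enough to check this on the faithful representation, where it says that
\[
t_H(V',x)\leq v(\det r(\Fr)|_{V'})
\]
for every $r$-stable subspace $V'$, with equality for the whole space. Here $t_H$ is the sum over $\Sigma$ of the filtration jumps. By \cite{CF} and the Tannakian formalism, $\hat H$-orbits of admissible pairs correspond to conjugacy classes of potentially crystalline parameters $\rho_{(r,x)}$ of type $(\tau,\lambda)$. The same holds for their deformations.

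Call $r$ \emph{generic} if it takes values in $\LT$ and $\alpha\circ r|_{I_E}\neq1$ for every root $\alpha$ of $\hat G$. In that case $\hat H^\circ\subset\hat T$, so the condition is open and closed on $\bV$. Moreover $\Fr$ acts on $(\Lie\hat G)^{I_F}$ with finite order. So if $V$ is any subquotient of $\ad\rho_{(r,x)}$, then $D_{\cris}(V^*(1))^{\vp=1}=0$, and by \cite[\S 3]{BK}
\begin{equation}\label{eqn:exp}
H^2(F,V)=0,\qquad \exp^*\colon H^1(F,V)/H^1_f(F,V)\xrightarrow{\ \sim\ }\Fil^0D_{\dR}(V).
\end{equation}
For $V=\ad\rho_{(r,x)}$ the target is $\fb_x$.

\subsection{Analyticity}\label{ss:analytic}

We now use a period map of the kind studied in \cite{PR}, \cite{Hellmann}, and \cite{EGH}. It is important that its image omits no non-classical point of the regions we need, since analytic continuation would otherwise fail.

\begin{prop}\label{prop:period}
There is an open subspace $\bV^a$ of the adic space $\bV^{\mathrm{ad}}$, whose classical points are the admissible pairs, with the following properties.
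\begin{enumerate}
\item Let $S$ be a quasi-compact open subspace of the analytification of a subvariety of $\bV$. If all classical points of $S$ are admissible, then $S\subset\bV^a$.
\item For $f\in\cO(\cX_G)$, the function $(r,x)\mapsto f(\rho_{(r,x)})$ is analytic on $\bV^a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Spf\cA$ be a surjective chart, with generic fiber $\cU$. By \cite[4.8.10, 4.8.12]{EG}, the potentially crystalline representations of the $\GL_n$-type induced by $(\tau,\lambda)$ form a closed substack of $\cX_{\GL_n}$ which is $p$-adic of finite type, and its versal rings are those of \cite{KisinPST}. The generic fiber of its preimage in $\Spf\cA$ is therefore an \emph{affinoid} $U'\subset\cU$. By \cite[2.7.7]{KisinPST}, the completion of $U'$ at a classical point is versal for the deformations which are crystalline over $K$. These are the deformations of the filtered parameter, which are unobstructed, so $U'$ is smooth.

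By Porat's theorem \cite{Porat}, \'etale $(\vp,\Gamma)$-modules over topologically finite type $\Lambda$-algebras are canonically overconvergent. So each representation of $\LG$ gives a module over the Robba ring of $U'$. Lemma~\ref{lemma:Dcris} then produces a tensor functor to vector bundles on $U'$ with a Weil action and filtrations. The conjugacy classes of the inertial and Hodge types are locally constant, and we keep only the part of $U'$ where they are $(\tau,\lambda)$. On an affinoid \'etale cover $U$ of it we get a map $\pi\colon U\to\bV^{\mathrm{ad}}$ with $\rho_u\cong\rho_{\pi(u)}$. By versality,
\[
\Pi\colon\hat H^{\mathrm{ad}}\times U\to\bV^{\mathrm{ad}},\qquad(h,u)\mapsto h\pi(u),
\]
is smooth. Let $\bV^a$ be its image, which is open. Every parameter over $\Qb$ has an integral model, so the classical points of $\bV^a$ are exactly the admissible pairs. By Lemma~\ref{lemma:values}, the two pullbacks of $f$ to the fiber product of $\Pi$ with itself agree at classical points. This fiber product is reduced, so $f$ descends along $\Pi$. This proves (2).

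For (1), let $H_0\subset\hat H^{\mathrm{ad}}$ be an affinoid neighborhood of $1$. Then $\Omega=\Pi(H_0\times U)$ is a quasi-compact open subspace, and $\bV^a=\hat H^{\mathrm{ad}}\cdot\Omega$. A quasi-compact open subspace of the analytification of a variety is a finite union of sets defined by finitely many inequalities between algebraic functions. Hence the assertion that every point of $S$ has an $\hat H$-translate in $\Omega$ is a first order statement about valued fields. It holds over $\Qb$. By the model completeness of algebraically closed valued fields \cite{Robinson}, it holds over every algebraically closed valued extension, of any rank. Applying this to the residue fields of the points of $S$ gives $S\subset\bV^a$.
\end{proof}

\begin{prop}\label{prop:leading}
Let $f\in\cO(\cX_G)$ and $m\geq0$. Let $Y\subset\bV^a$ be open, and suppose that at each classical point $(r,x)$ of $Y$ the parameter $r$ is generic and $\ord_{\rho_{(r,x)}}f\geq m$.
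\begin{enumerate}
\item For $\rho=\rho_{(r,x)}$, the degree $m$ term of $f_\rho$ is the composite of $\exp^*$ with a polynomial $P(r,x,\cdot)$ on $\fb_x$. The function $P$ is analytic on the total space of the bundle $\fb_x$ over $Y$.
\item Suppose that a formal arc $R^\square_\rho\to\Qb[[s]]$ kills all derivatives of $f_\rho$ of order less than $m$. Let $u\in\fb_x$ be the image under $\exp^*$ of its tangent vector. Then $P$ vanishes to order at least $m$ at $(r,x,u)$.
\end{enumerate}
\end{prop}

\begin{proof}
Keep the notation of the previous proof, and restrict to the open part of $U$ lying under $\Pi^{-1}(Y)$. By (\ref{eqn:exp}), $\cU$ is smooth at the corresponding points, and $\exp^*$ identifies each classical fiber of the normal bundle $N$ of $U'$ in $\cU$ with $\fb_x$.

We check that this identification is analytic. After scaling, a vector field of $\cU$ along $U'$ gives a first order deformation of the \'etale module attached to $\LG\subset\GL_n$. By \cite{Porat}, it gives a self-extension $\widetilde D$ of the associated module $D$ over the Robba ring. For large $h$, the Lie algebra of $\Gamma$ acts on the vector bundle $t^{-h}\widetilde D^+_{\mathrm{dif}}/t^h\widetilde D^+_{\mathrm{dif}}$ by an operator $\nabla$ with constant integer eigenvalues. Its generalized kernel is a self-extension of $D_{\dR}(D)$, with scalars extended to a finite level of the tower. So $\nabla$ induces an analytic endomorphism of that bundle. At each classical point this endomorphism is $\exp^*$ of the extension class, up to a universal sign, by Kato's formula \cite[II.1.4.1]{Kato}.

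Let $J$ be the ideal of $U'$. The hypothesis on orders says that $f\in J^m$ over the region under consideration. The class of $f$ in $J^m/J^{m+1}$ is an analytic function on $N$ whose restriction to each fiber is the degree $m$ term of $f$. By Lemma~\ref{lemma:values} these terms are compatible with all isomorphisms of parameters, so the function descends along $\Pi$. This gives (1).

For (2), the hypothesis on the arc is unaffected by formally smooth extensions, so we may lift the arc to $\cU$. Choose formal coordinates $(a,b)$ with $J=(b)$, and write the arc as $(a(s),b(s))$. The derivatives of order less than $m$ in $(a,b)$ of $s^{-m}f(a,sb)$ vanish at $(a(s),b(s)/s)$. At $s=0$ this function is the leading term of $f$, and this point is $(0,b'(0))$. Orders of vanishing are preserved by the smooth map $\Pi$, and (2) follows.
\end{proof}

\subsection{Principal series types}\label{ss:laurent}

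Let $r$ be an $\LT$-valued Weil parameter. Some power $r(\Fr)^N$ lies in $\hat A$, and we put $\nu(r)=v(r(\Fr)^N)/N\in X_*(\hat A)_{\bQ}$. For $z\in\hat A$, let $r_z$ be the unramified twist with $r_z(\Fr)=zr(\Fr)$. For $\kappa\in X_*(\hat T)^\Sigma$, let $\ov\kappa\in X_*(\hat A)_\bQ$ be the $Q$-average of $\sum_\sigma\kappa_\sigma$.

Identify $w\in W^\Sigma$ with the corresponding $\hat T^\Sigma$-fixed point of $\cF$, and let $\cF_w$ be the $\hat T^\Sigma$-stable open affine cell around it. For nonempty $J\subset W^\Sigma$, put $\cF_J=\bigcap_{w\in J}\cF_w$, and let $\Delta_J$ be the convex hull of the points $\ov{w\lambda}$ for $w\in J$. Polytopes of this kind appear in \cite{ST} and \cite{BS}.

\begin{lemma}\label{lemma:admissible}
Let $r$ be an $\LT$-valued Weil parameter.
\begin{enumerate}
\item If $(r,x)$ is admissible, then $\nu(r)\in\Delta_{W^\Sigma}$.
\item If $Z_{\hat G}(r)^\circ=\hat A$, $x\in\cF_J$, and $\nu(r)\in\Delta_J$, then $(r,x)$ is admissible.
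\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in X^*(\hat T)^Q$, the irreducible representation of extreme weight $\xi$ extends to $\LG$, and its $\xi$-weight line is $r$-stable. Admissibility gives $\langle\xi,\nu(r)\rangle\geq\min_w\langle\xi,\ov{w\lambda}\rangle$, which proves (1).

For (2), the Harder--Narasimhan filtrations of the filtered modules attached to $(r,x)$ are $r$-stable and compatible with tensor products \cite{Totaro}. The Zariski closure of the image of $r$ is reductive, so they are split by a rational cocharacter commuting with $r$. This cocharacter lies in $\hat A$, and thus each step $V'$ is $\LT$-stable. Let $\xi$ be the weight of $\det V'$. The function $t_H(V',\cdot)$ on $\cF$ is upper semicontinuous and $\hat T^\Sigma$-invariant, and each $w\in J$ is in the closure of the orbit of $x$. Therefore
\[
t_H(V',x)\leq\min_{w\in J}\langle\xi,\ov{w\lambda}\rangle\leq\langle\xi,\nu(r)\rangle=v(\det r(\Fr)|_{V'}).
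\]
Equality holds for the whole representation, so the Harder--Narasimhan filtration is trivial.
\end{proof}

Call $\rho_{(r,x)}$ a \emph{principal point} if $r$ is generic and, for some $J$, we have $x\in\cF_J$ and $\nu(r)\in\Delta_J$. Here $\tau$ and $\lambda$ are allowed to vary. For fixed $(\tau,\lambda)$ these conditions define an open subspace of $\bV^{\mathrm{ad}}$. It lies in $\bV^a$ by Lemma~\ref{lemma:admissible} and Proposition~\ref{prop:period}(1). Given $r$, let $\hat A_J\subset\hat A^{\mathrm{ad}}$ be the connected affinoid defined by $\nu(r_z)\in\Delta_J$. Let $\widetilde\fg=\{(x,u)\in\cF\times\fg\colon u\in\fb_x\}$ be the Grothendieck--Springer resolution.

\begin{prop}\label{prop:laurent}
Suppose that $\ord_\rho f\geq m$ at every principal point $\rho$, and let $r$ be generic. There are regular functions $P_\xi$ on $\widetilde\fg$, indexed by $\xi\in X^*(\hat A)$ and homogeneous of degree $m$ in $u$, such that
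\[
P(r_z,x,u)=\sum_\xi P_\xi(x,u)z^\xi
\]
for every $J$ and all $(z,x)\in\hat A_J\times\cF_J$. In particular, for any $f$ there are constants $c_\xi$ with $f(\rho_{(r_z,x)})=\sum_\xi c_\xi z^\xi$ on all of these sets.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:leading}, $P$ is analytic over each $\hat A_J\times\cF_J$. So it has a unique Laurent expansion there, whose coefficients are analytic sections of $\mathrm{Sym}^m\fb_x^*$ on $\cF_J$. If $w\in J$, then the coefficients for $J$ and for $\{w\}$ agree on $\cF_J$, since both are computed on $\hat A_{\{w\}}\times\cF_J$. The sets $\cF_w$ cover $\cF$. Hence the coefficients glue to sections on $\cF$, which are algebraic by GAGA. For the last statement take $m=0$.
\end{proof}

We also need to know which principal points are reducible. Put $\fb=(\Lie\hat B)^\Sigma$.

\begin{lemma}\label{lemma:borel}
Let $r$ be generic with $\nu(r)=\ov{w\lambda}$.
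\begin{enumerate}
\item The parameter $\rho_{(r,w)}$ may be taken to have values in $\LT$. If $x\in\hat B^\Sigma w$, then $\rho_{(r,x)}$ may be taken to be an $\LB$-valued lift of it, and $\Fil^0D_{\dR}(\Lie\hat B)=\fb\cap\fb_x$.
\item If $w\lambda$ is antidominant, then every $\LB$-valued lift of $\rho_{(r,w)}$ is of this form up to conjugacy. In particular it is a principal point.
\end{enumerate}
The same holds for the opposite Borel subgroup, with ``dominant'' in (2).
\end{lemma}

\begin{proof}
For $x=bw$, the cocharacter $b(w\lambda)b^{-1}$ and $r$ define an exact tensor functor from representations of $\LB$ to filtered modules. Irreducible representations factor through $\LT$ and go to admissible modules, by Lemma~\ref{lemma:admissible} for the group $T$. Admissibility is closed under extensions, and (1) follows.

Let $\hat N$ be the unipotent radical of $\hat B$, with Galois action through $\rho_{(r,w)}$. The construction just given defines a map $\hat N^\Sigma\to H^1(F,\hat N)$, and (2) asks that it be surjective. It is compatible with the central series of $\hat N$ given by heights of roots. On a graded piece $V$ it is, up to sign, the Bloch--Kato exponential $D_{\dR}(V)\to H^1(F,V)$. This is injective because $\Fil^0D_{\dR}(V)=0$ and $D_{\cris}(V)=0$. It is then bijective by the Euler characteristic formula, as $H^0(F,V)=H^2(F,V)=0$. Induction along the series proves (2).
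\end{proof}

Finally, we express the parameters $\rho_{(r,w)}$ in terms of characters. View $\kappa\in X_*(\hat T)^\Sigma$ as the algebraic character $t\mapsto\prod_\sigma\sigma(\kappa_\sigma(t))$ of $T(F)$. Let $\chi$ be the smooth character corresponding to $r$. The torus $\hat A$ is dual to the maximal split quotient of $T$. So $r_z$ corresponds to $\chi\cdot z^{\val}$, where $\val\colon T(F)\to X^*(\hat A)$ has finite cokernel and its kernel is the maximal compact subgroup $T^1$. The description of potentially crystalline characters by Lubin--Tate theory over $E$ shows that $\chi\cdot(w\lambda)^{-1}$ is $\Zb^\times$-valued exactly when $\nu(r)=\ov{w\lambda}$, and that then
\begin{equation}\label{eqn:split}
\rho_{(r,w)}\cong\rho_{\chi\cdot(w\lambda)^{-1}} .
\end{equation}
For a root $\alpha$ of $\hat G$, regarded as a cocharacter of $T_E$, let $T_\alpha=N_{E/F}(\alpha(\cO_E^\times))$. This is an infinite closed subgroup of $T^1$, and $r$ is generic if and only if $\chi$ is nontrivial on every $T_\alpha$.

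\section{Proof of Theorem~\ref{theorem:main}}

We show that $f\mapsto\mu_f$ is injective with image $\Lambda[[Z(F)]]$. Choose an embedding of $Z$ in a torus $R=\Res_{E/F}\Gm^a$, and put $G'=(G\times R)/Z$. The center of $G'$ is $R$, so the derived group of $\hat G'$ is simply connected with quotient $\hat R$. There is a surjection $\hat G'\to\hat G$ whose kernel is the torus $\hat C$ dual to $R/Z$. The map $\cX_{G'}\to\cX_R$ and the description of rank one modules give a character
\[
\omega'\colon R(F)\to\cO(\cX_{G'})^\times,
\]
and $\mu_{\omega'(z)}$ is the Dirac measure $[z]$ by functoriality for tori. By Lemma~\ref{lemma:lift}, the pullback $\cO(\cX_G)\to\cO(\cX_{G'})$ is injective.

\subsection{Every component meets the torus}\label{ss:meet}

\begin{lemma}\label{lemma:idempotent}
Let $e\in\cO(\cX_G)$ be idempotent, and let $(r,x)$ be admissible, where $r$ is $\LT$-valued but not necessarily generic. Then $e(\rho_{(r,x)})=e(\rho_{(r_z,1)})$ for some $z$ with $\nu(r_z)=\ov\lambda$.
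\end{lemma}

\begin{proof}
By Proposition~\ref{prop:period}, $e$ is constant on connected subspaces of $\bV^a$. Choose $N$ with $r(\Fr)^N\in\hat A$. No root is trivial on $\hat A$, so the conditions $\alpha(r_z(\Fr)^N)\neq1$ define a dense Zariski open subset $\hat A'\subset\hat A$. On it, $Z_{\hat G}(r_z)^\circ=\hat A$. Put $J=W^\Sigma$. Since $\bV^a$ is open, we can move within a small polydisc to a pair $(r_z,x)$ with $z\in\hat A'$ and $x\in\cF_J$. By Lemma~\ref{lemma:admissible}(1), $z\in\hat A_J$. The spaces $(\hat A_J\cap\hat A')\times\cF_J$ and $(\hat A_{\{1\}}\cap\hat A')\times\cF_1$ are connected, and they meet. They lie in $\bV^a$ by Lemma~\ref{lemma:admissible}(2) and Proposition~\ref{prop:period}(1). The second contains points $(z,1)$.
\end{proof}

\begin{prop}\label{prop:meet}
Every connected component of $\cX_G$ contains the reduction of some $\rho_\delta$ with $\delta=\chi\lambda^{-1}$, where $\chi$ is smooth and $\lambda$ is regular dominant.
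\end{prop}

\begin{proof}
Take $\bar\rho$ as in Lemma~\ref{lemma:residual}. Its image in $W\rtimes Q$ is given by an unramified cocycle, sending $\Fr$ to some $w\in W^{I_F}$. The Tits lift of $w$ is fixed by $I_F$, so it defines a parameter $\rho_0$ over $\Lambda$ with finite image and $\rho_0(I_F)\subset Q$. Let $K$ be the field it cuts out, and let $\hat S$ be $\hat T$ with Galois action through $\rho_0$. Then $\bar\rho$ is the product of $\bar\rho_0$ and a cocycle in $\hat S(k)$. By Lemma~\ref{lemma:lift}, applied to the induced torus $\hat S'=\Ind_1^{\Gal(K/F)}\hat S$, we may assume that this cocycle is $\cores(\bar c)$ for some $\bar c\colon\Gal_K\to\hat T(k)$.

Every mod $p$ character of $\Gal_K$ has a crystalline lift, and the weights of the lift can be changed by any sufficiently divisible integers. So we can choose a crystalline lift $c$ for which $\rho=\cores(c)\rho_0$ has regular Hodge type. The parameter $\rho$ lifts $\bar\rho$, is crystalline over $K$, and factors through $\hat S'\rtimes\Gal(K/F)$. Its Weil parameter $r$ factors in the same way. Since $\hat S'$ is induced, it has no $H^1$ for the inertia subgroup of $\Gal(K/F)$. Hence, after conjugation, $r(I_F)\subset Q$. Also $r(\Fr)$ is semisimple, so Lemma~\ref{lemma:steinberg} conjugates $r$ into $\LT$. Now apply Lemma~\ref{lemma:idempotent} to the idempotent of the component, and use (\ref{eqn:split}).
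\end{proof}

\subsection{Injectivity}\label{ss:inj}

The following lemma takes the place of the infinite fern. Let $\fb^-$ be the Borel subalgebra opposite to $\fb$.

\begin{lemma}\label{lemma:norm}
Let $P$ be a regular function on $\widetilde\fg$, homogeneous of degree $m\geq1$ in $u$. If $P$ vanishes to order at least $m$ at every $(x,u)$ with $u\in\fb\cup\fb^-$, then $P=0$.
\end{lemma}

\begin{proof}
The map $\widetilde\fg\to\fg$ is proper, and it is finite \'etale of degree $d=|W^\Sigma|$ over the regular semisimple locus. So the norm of $P$ is a polynomial $N$ on $\fg$, homogeneous of degree $md$. It vanishes to order at least $md$ at each regular semisimple $u\in\fb\cup\fb^-$. For such $u$, the polynomial $y\mapsto N(u+y)$ has no terms of degree less than $md$, so it equals $N(y)$. Thus $N$ is invariant under translation by $\fb+\fb^-=\fg$. A constant form of positive degree is $0$, and $P=0$ because $\widetilde\fg$ is integral.
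\end{proof}

\begin{prop}\label{prop:infinite}
If $\mu_f=0$, then $f_\rho=0$ for every principal point $\rho$.
\end{prop}

\begin{proof}
Suppose not, and let $m$ be the minimum of $\ord_\rho f$ over all principal points. By (\ref{eqn:split}), the constants $c_\xi$ of Proposition~\ref{prop:laurent} vanish, so $m\geq1$. We will show that every $P_\xi$ in that proposition is $0$, which contradicts the choice of $m$. By Lemma~\ref{lemma:norm} and the symmetry between the two Borel subgroups, it is enough to show that $P_\xi$ vanishes to order $m$ at $(x,u)$ whenever $u\in\fb\cap\fb_x$.

Let $w$ be such that $x\in\hat B^\Sigma w$, so that $x\in\cF_w$. Let $z$ be a classical point of $\hat A_{\{w\}}$ and put $\rho=\rho_{(r_z,x)}$. By Lemma~\ref{lemma:borel}(1), we may take $\rho$ to have values in $\LB$, and after conjugating by $\hat T$, in $\LB(\Lambda)$. Let $\rho_T$ be its projection to $\LT$. Consider pairs $(c,\rho')$ in which $c\colon\Gal_E\to\hat T$ deforms the trivial mod $p$ homomorphism and $\rho'$ is an $\LB$-valued framed deformation of $\bar\rho$ with projection $\cores(c)\rho_T$. Let $\cY$ be the generic fiber of the formal scheme of such pairs. By (\ref{eqn:exp}), the map $(c,\rho')\mapsto c$ is smooth at $(1,\rho)$. Corestriction is surjective on $H^1$ with rational coefficients, so the tangent space of $\cY$ at $(1,\rho)$ surjects onto $H^1(F,\Lie\hat B)$.

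Consider the crystalline $c$ for which the Hodge cocharacter of $\cores(c)\rho_T$ is regular antidominant. These are Zariski dense in every small polydisc around $1$. Indeed, local coordinates are given by the weights and the value at a uniformizer. The weights may be any sufficiently divisible integral vector in a translate of an open cone, and the value may be anything near $1$. For such $c$, the Weil parameter of $\cores(c)\rho_T$ agrees with $r$ on $I_E$, so it is generic. By Lemma~\ref{lemma:borel}(2), every $\rho'$ above such a $c$ is a principal point. Hence $\ord_{\rho'}f\geq m$ on a Zariski dense subset of a neighborhood of $(1,\rho)$ in $\cY$.

The generic fiber of $\Spf R^\square_{\bar\rho}$ is smooth at $\rho$. So all derivatives of $f$ on it of order less than $m$ vanish on that neighborhood. By (\ref{eqn:exp}) for $V=\Lie\hat B$ and Lemma~\ref{lemma:borel}(1), $u$ is the image under $\exp^*$ of the tangent vector of a formal arc in $\cY$. Proposition~\ref{prop:leading}(2) now shows that $P$ vanishes to order $m$ at $(r_z,x,u)$. This holds for every $z\in\hat A_{\{w\}}$, so each Laurent coefficient $P_\xi$ vanishes to order $m$ at $(x,u)$.
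\end{proof}

\begin{prop}\label{prop:injective}
If $\mu_f=0$, then $f=0$.
\end{prop}

\begin{proof}
Pulling back to $\cX_{G'}$, we may assume that $G=G'$. Let $R_0$ be the group of $p$-power torsion in $R(F)$. For a character $\psi\colon R_0\to\Lambda^\times$, let $\cX^\psi\subset\cX_G$ be the closed substack on which $\omega'|_{R_0}=\psi$. It has the same underlying space as $\cX_G$. By Theorem~\ref{theorem:PQ}, its versal rings are domains, and as $\psi$ varies they are the irreducible components of the reduced versal rings of $\cX_G$. So it suffices to show that $f$ vanishes on each $\cX^\psi$.

The ring of a chart of $\cX^\psi$ is a finite product of domains, since its completed local rings are domains. Thus the closed points at which the germ of $f|_{\cX^\psi}$ is zero are the closed points of a union of connected components. It remains to find one such point in each component. Take $\delta=\chi\lambda^{-1}$ as in Proposition~\ref{prop:meet}. Twisting by characters of $p$-power order does not change the reduction. By one such twist we arrange that $\rho_\delta$ lies on $\cX^\psi$. Next choose a homomorphism $T(F)\to\bZ_p$ which is nonzero on every $T_\alpha$, and twist by its composite with a character of large $p$-power order. This makes $\chi$ generic and does not affect $\psi$. Now $\rho_\delta$ is a principal point, and $f$ vanishes to infinite order there by Proposition~\ref{prop:infinite}. Hence $f$ is zero in the versal domain containing it.
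\end{proof}

\subsection{The support of the measure}\label{ss:support}

\begin{lemma}\label{lemma:W-fixed}
The support of $\mu_f$ consists of elements of $T(F)$ fixed by $W$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth character which is nontrivial on every $T_\alpha$. Evaluate Proposition~\ref{prop:laurent} at $x=w$ and use (\ref{eqn:split}). Comparing Laurent coefficients gives
\[
c_\xi=\int_{\val=\xi}\chi\cdot(w\lambda)^{-1}\,d\mu_f
\]
for every $w\in W^\Sigma$. Let $\mu'$ be the restriction of $(\lambda^{-1}-(w\lambda)^{-1})\mu_f$ to a coset of $T^1$. It is a bounded measure with $\int\chi\,d\mu'=0$ for all such $\chi$. Choose $t_\alpha\in T_\alpha$ of infinite order. The convolution of $\mu'$ with $\prod_\alpha([t_\alpha]-1)$ kills every smooth character, so it is zero. Each $[t_\alpha]-1$ is a nonzerodivisor in $\Lambda[[T^1]]$, and thus $\mu'=0$. Therefore $\lambda=w\lambda$ on the support of $\mu_f$. The regular dominant $\lambda$ generate $X_*(\hat T)^\Sigma$, and the lemma follows.
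\end{proof}

The group $T^W$ can be larger than $Z$, as it is for $\PGL_2$.

\begin{prop}\label{prop:support}
The measure $\mu_f$ lies in $\Lambda[[Z(F)]]$.
\end{prop}

\begin{proof}
Let $t$ be in the support, and suppose that $\beta(t)\neq1$ for a simple root $\beta$ of $G_E$. By Lemma~\ref{lemma:W-fixed}, $\beta^\vee(\beta(t))=1$. So the rank one subgroup attached to $\beta$ is $\PGL_2$, and $\beta^\vee\in2X_*(T)$. Distinct roots in the $Q$-orbit of $\beta$ are then orthogonal, because their Cartan integers are even and lie in $\{0,-1\}$. The standard Levi subgroup attached to this orbit is consequently $\Res_{F'/F}\PGL_2\times S$, with $S$ a torus, and $T(F)=F'^\times\times S(F)$.

Fix a character $\psi$ of $S(F)$ of finite order. Pulling back $f$ along the resulting map from the stack for $\PGL_2$ over $F'$ gives a function whose measure is the pushforward of $\psi\mu_f$ to $F'^\times$. By Lemma~\ref{lemma:PGL2}, this is supported at $1$. Since $\psi$ is arbitrary, $\mu_f$ is supported on $S(F)$. This contradicts $\beta(t)\neq1$.
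\end{proof}

\subsection{Central characters in families}\label{ss:central}

It remains to show that $\omega'(z)$ descends to $\cX_G$ for $z\in Z(F)$. Lemma~\ref{lemma:lift} gives this formally at each closed point. To pass between closed points we need to lift curves.

\begin{lemma}\label{lemma:curves}
Let $Y$ be a smooth connected curve over $k$, let $Y\to\cX_G$ be a morphism, and let $y\in Y(k)$. There is an irreducible variety $Y'$, and a dominant map $Y'\to Y$ with $y$ in its image, such that $Y'\to\cX_G$ lifts to $\cX_{G'}$.
\end{lemma}

\begin{proof}
Let $A=k[[s]]$ be the completed local ring at $y$, with fraction field $\mathcal K$. We allow ourselves finite extensions of $A$. The stacks are limit preserving, so it is enough to lift the given $A$-point. The reduced substack of $\cX_{G'}\times_{\cX_G}Y$ is of finite type and surjects onto $Y(k)$ by Lemma~\ref{lemma:lift}. So we may assume that the $\mathcal K$-point lifts.

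The ring $\bA_{E,A}$ is a product of copies of the principal ideal domain $A((X))$, indexed by a finite set $J$. We first trivialize the $\hat G$-torsor over it. Torsors over $\ov{\mathcal K}((X))$ are trivial by the theorem of Steinberg and Borel--Springer. By henselian approximation, our torsor is trivial over $\mathcal K((X))$ after a finite extension. Since $\mathcal K[[X]]$ is the completion of $A[[X]]$ at the prime $(X)$, gluing extends the torsor to the punctured spectrum of $A[[X]]$. It then extends to $A[[X]]$ by \cite[6.13]{CTS}, so it is trivial.

Our point is thus a cocycle $c$ of the monoid $\vp^{\mathbf N}\times\Gamma_{E/F}$ in $\hat G(\bA_{E,A})$. By Hilbert's Theorem 90, its generic lift is a cocycle $c'$ in $\hat G'(\bA_{E,\mathcal K})$ above $c$. The map $\hat G'(\bA_{E,A})\to\hat G(\bA_{E,A})$ is surjective, so the failure of $c'$ to be integral is a cocycle $\bar c$ with values in $X_*(\hat C)\otimes(\bA_{E,\mathcal K}^\times/\bA_{E,A}^\times)$. Taking valuations of leading coefficients gives an equivariant exact sequence
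\[
1\to\big((1+X\mathcal K[[X]])/(1+XA[[X]])\big)^J\to\bA_{E,\mathcal K}^\times/\bA_{E,A}^\times\to\bZ^J\to0 .
\]
Let $d$ be the image of $\bar c$ in $X_*(\hat C)\otimes\bZ^J$. It vanishes on an open subgroup of $\Gamma_{E/F}$, since $\Hom(\bZ_p,\bZ)=0$. So $s^{d}$ is a continuous cocycle in $\hat C(\bA_{E,\mathcal K})$, and after dividing $c'$ by it we have $d=0$. The operator $\vp-1$ is bijective on the first term of the sequence. Changing $c'$ by a coboundary from $\hat C$, we may therefore assume that $\bar c(\vp)=1$. The cocycle relation then shows that each $\bar c(\gamma)$ is fixed by $\vp$, so it is trivial. Hence $c'$ is defined over $A$.
\end{proof}

\begin{prop}\label{prop:central}
For $z\in Z(F)$ there is $\omega(z)\in\cO(\cX_G)^\times$ with $\mu_{\omega(z)}=[z]$.
\end{prop}

\begin{proof}
Let $\rho$ be a parameter over a finite local ring $A$. Lift it to a parameter $\rho'$ for $G'$ over a finite faithfully flat $A$-algebra. Two lifts differ by a cocycle in $\hat C$. The corresponding character of $R(F)$ is trivial on $Z(F)$, as one sees by composing with complex characters of the finite unit group and using functoriality for tori. So the value of $\omega'(z)$ at $\rho'$ is independent of the lift, and it lies in $A$ by descent. For each chart $\Spf\cA$ and each closed point $x$, this defines an element $\omega_x\in\hat{\cA}_x^\times$. We must show that these germs come from an element of $\cA$.

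First we treat a power of $z$. For a suitable $N$ we have $z^N=N_{E/F}(z_1)$ with $z_1\in Z^\circ(E)$. Restrict a point of $\cX_G$ to $E$, push it to $\hat G/\hat G_{\mathrm{der}}$, and evaluate the resulting character of $Z^\circ(E)$ at $z_1$. This gives a unit $u$ on $\cX_G$ with $\mu_u=[z^N]$. By Proposition~\ref{prop:injective} its pullback is $\omega'(z)^N$. Hence $\omega_x^N=u$.

Assume that $\Lambda$ contains the $N$th roots of unity. By Theorem~\ref{theorem:PQ}, $\cA'=\cA[y]/(y^N-u)$ is reduced and $\Lambda$-flat. Let $\cN$ be the normalization of one of its irreducible components. If $c$ is a closed point of $\cN$ above $x$, then $\hat{\cN}_c$ is a domain by excellence. So $\zeta_c=y/\omega_x$ is a root of unity in $\Lambda$. We claim that it does not depend on $c$.

Consider the noetherian formal stack $\mathcal Z=\cX_{G'}\times_{\cX_G}\Spf\cN$. On the versal ring at a closed point above $c$, the function $y/\omega'(z)$ is the constant $\zeta_c$. Moreover, $\Lambda$ injects into this ring. Indeed, $c$ lifts to a point of characteristic $0$, and the reduction of that point modulo any $p^i$ lifts to $G'$ over a finite flat extension. The reduction of the lift can be prescribed, by twisting with the Teichm\"uller lift of a cocycle in $\hat C(k)$. It follows that $\zeta$ is locally constant on the closed points of $\mathcal Z$. By Lemma~\ref{lemma:curves}, $\zeta_c$ is constant along every connected curve in the reduced subscheme of $\Spf\cN$. This scheme is connected, since $\cN$ is a complete domain, and the claim follows.

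Let $\cA''$ be the reduced quotient of $\cA'$ defined by the components with $\zeta=1$. By the claim, its base change to $\hat{\cA}_x$ is the union of the formal branches on which $y=\omega_x$, and this is $\hat{\cA}_x$ itself. So $\cA\to\cA''$ is an isomorphism, and $y$ gives an element of $\cA$ with germs $\omega_x$. These elements are compatible on all charts. The resulting function $\omega(z)$ pulls back to $\omega'(z)$, so its measure is $[z]$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theorem:main} and~\ref{theorem:components}]
By Propositions~\ref{prop:injective} and~\ref{prop:support}, $f\mapsto\mu_f$ is a continuous injection $\cO(\cX_G)\to\Lambda[[Z(F)]]$. Write $Z(F)$ as the product of a finitely generated group and $\bZ_p^b$. For a topological generator $z$ of one of the factors $\bZ_p$, the function $\omega(z)-1$ vanishes at all closed points, so it is topologically nilpotent. Sending generators $z$ to $\omega(z)$ therefore defines a continuous homomorphism $\Lambda[[Z(F)]]\to\cO(\cX_G)$. It is a right inverse of $f\mapsto\mu_f$, and hence the inverse. Uniqueness follows from Proposition~\ref{prop:injective}, and the statement about the Bernstein center from Lemma~\ref{lemma:center}.

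Connected components and blocks both correspond to primitive idempotents of $\Lambda[[Z(F)]]$. The group $Z(F)$ is the product of $Z'$, a free abelian group, and a pro-$p$ group. So these idempotents are those of $\Lambda[Z']$.
\end{proof}

\appendix

\section{The group $\PGL_2$}\label{appendix}

Here we exclude the noncentral element of $T^W$. The proof uses only results preceding Proposition~\ref{prop:support}. Let $q$ be the order of the residue field of $F$.

\begin{lemma}\label{lemma:PGL2}
Let $G=\PGL_2$, and identify $T(F)$ with $F^\times$. For every $f\in\cO(\cX_G)$, the measure $\mu_f$ is supported at $1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:W-fixed}, after subtracting a constant we have $\mu_f=b[-1]$. Suppose that $b\neq0$. By Proposition~\ref{prop:injective}, $f^2=b^2$. The charts of $\cX_G$ are products of $\Lambda$-flat domains by Theorem~\ref{theorem:PQ}. So $e=f/b$ is a locally constant function $\cX_G\to\{\pm1\}$, and $e(\delta\oplus\delta^{-1})=\delta(-1)$. If $p=2$ this is impossible, since some $\delta$ with trivial reduction has $\delta(-1)=-1$.

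Let $p$ be odd. Suppose that $\rho$ is potentially crystalline, with Weil representation $\chi\oplus\chi^{-1}$ and filtration jumps $\pm j_\sigma$, where all $j_\sigma>0$. Lemma~\ref{lemma:idempotent} and (\ref{eqn:split}) give
\begin{equation}\label{eqn:sign}
e(\rho)=\chi(-1)(-1)^{\sum_\sigma j_\sigma}.
\end{equation}
Let $F_2/F$ be the unramified quadratic extension, with conjugation $a\mapsto\bar a$, and let $\eta$ be the unramified quadratic character of $F_2^\times$. For $j=(j_\sigma)$ put
\[
\psi_j(a)=\eta(a)\prod_\sigma\sigma(a/\bar a)^{j_\sigma},\qquad\rho_j=\Ind_{F_2}^F\psi_j .
\]
Then $\rho_j$ has determinant $1$. It is crystalline with jumps $\pm j_\sigma$, and its Weil representation $\Ind\eta$ is a sum of unramified characters.

Let $\chi$ be a ramified quadratic character of $F^\times$. For any $\sigma$, the characters $\chi\circ N_{F_2/F}$ and $\sigma(a/\bar a)^{(q+1)/2}$ are congruent: both are trivial on $F^\times$, and both reduce on units to $a\mapsto a^{(q^2-1)/2}$. Hence $\rho_j\otimes\chi$ and $\rho_{j'}$ have the same reduction, where $j'$ is obtained from $j$ by adding $(q+1)/2$ to one entry. By (\ref{eqn:sign}), $\chi(-1)=(-1)^{(q+1)/2}$. But $\chi(-1)=(-1)^{(q-1)/2}$, a contradiction.
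\end{proof}

\end{document}
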